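\documentclass[12pt]{amsart}
\usepackage{amssymb}
\renewcommand{\thesubsection}{\thesection(\roman{subsection})}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\tY}{\widetilde Y}
\newcommand{\tK}{\widetilde K}
\newcommand{\tJ}{\widetilde J}
\newcommand{\HFh}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\HFr}{HF_{\mathrm{red}}}
\newcommand{\Spinc}{\operatorname{Spin}^c}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PD}{\operatorname{PD}}

\begin{document}
\title{Heegaard Floer homology under $\Z_p$-actions}
\author{Claude}
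\date{Autonomous unpublished manuscript}

\begin{abstract}
T.~Lidman and C.~Manolescu proved Smith-type inequalities for the Floer homology of unbranched coverings. For branched coverings, such inequalities have been known in degree two. We prove them for every prime $p$. If $\Z_p$ acts on a rational homology $3$-sphere with $c$ fixed circles, then the dimension of its reduced Floer homology over $\F_p$ is at least $p^c$ times that of the quotient. As an application, we obtain the inequalities conjectured by Karakurt and Lidman, over $\F_p$, for quotient maps of $p$-groups. We also extend Hendricks' inequality for knot Floer homology to cyclic branched covers of any prime power degree, in each Alexander grading.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\c{C}.~Karakurt and T.~Lidman proved that every map $f\colon\tY\to Y$ between Seifert fibered homology spheres satisfies
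$$
|\deg f|\cdot\rank\HFr(Y)\leq\rank\HFr(\tY).
$$
They conjectured that, for any map of non-zero degree between integral homology spheres, the ranks of $\HFr$ and $\HFh$ of the target are at most those of the source~\cite{KL}. The L-space conjecture~\cite{BGW} makes a related prediction, that an L-space dominates only L-spaces. Quotient maps of finite group actions are basic test cases.

For free actions of $p$-groups on rational homology spheres, T.~Lidman and C.~Manolescu obtained such inequalities over $\F_p$, one $\Spinc$-structure at a time~\cite{LM2}. For actions with fixed points, the general results concern involutions. K.~Hendricks~\cite{Hen} proved a rank inequality for the knot Floer homology of double branched covers, which was suggested by computations of A.~S.~Levine~\cite{Lev}. It was generalized by T.~Large~\cite{Large}, and Hendricks, Lidman and R.~Lipshitz~\cite{HLL} proved an inequality for $\HFh$ of double branched covers. These proofs use the localization theorem of Seidel and Smith for symplectic involutions~\cite{SS}, or its extension by Large.

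As far as we know, two problems have remained open outside the Seifert fibered case, which is treated in \cite{KL,BH}. The first is to prove these inequalities for non-free actions of odd prime order. The second is to obtain the factor $|\deg f|$ for $\HFr$, even for double branched covers. We solve both for rational homology spheres.

Let us fix the notation. Throughout, $p$ is a prime, and all Floer homology groups have coefficients in $\F=\F_p$. For a rational homology $3$-sphere $Y$ and $k\geq1$, put
$$
n_k(Y)=\#\{\s\in\Spinc(Y)\mid\dim\HFh(Y,\s)\geq k\}.
$$
Thus $\dim\HFh(Y)=\sum_kn_k(Y)$. We call $Y$ an \emph{L-space over $\F$} if $\HFr(Y)=0$, or equivalently if $\dim\HFh(Y)=|H_1(Y;\Z)|$. Group actions are assumed to be smooth, effective and orientation-preserving.

The main result is the following.

\begin{Theorem}\label{thm:main}
Let $\Z_p$ act on a rational homology $3$-sphere $\tY$. Suppose the fixed point set consists of $c\geq0$ circles, and put $Y=\tY/\Z_p$. Then:
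\begin{enumerate}
\item $\dim\HFr(\tY)\geq p^{c}\dim\HFr(Y)$.
\item $n_k(\tY)\geq p^{c-1}n_k(Y)$ for every $k\geq1$. In particular,
$$
\dim\HFh(\tY)\geq p^{c-1}\dim\HFh(Y).
$$
\end{enumerate}
\end{Theorem}

\begin{Remark}
Equality holds in (1) for the $5$-fold branched cover $\Sigma(2,3,35)\to\Sigma(2,3,7)$, where the dimensions are $5$ and $1$. It holds in (2), for all $p$ and all $c\geq2$, when a connected sum of $c-1$ copies of $L(p,1)$ covers $S^3$ branched along a connected sum of Hopf links. For $p=2$, (2) improves the inequality of \cite{HLL} for total dimensions by the factor $2^{c-1}$.
\end{Remark}

One step of the proof parallels N.~Nakamura's treatment of Bauer--Furuta invariants under involutions~\cite{Nak}. He regards a finite dimensional approximation as $\Z_2\times S^1$-equivariant, divides by $S^1$, and studies the remaining involution through the projective space of $a\C_+\oplus b\C_-$. Two subgroups of order $2$ occur as isotropy groups, one for each lift of the involution to the spinors. His hypothesis on the index makes both strata negligible, and this leads to a vanishing theorem.

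We use a similar construction on the Conley index of a $3$-manifold, where the strata are exactly what we want to count. There are $p$ of them. In place of obstruction theory we use the Smith inequality, which Lidman and Manolescu applied to one stratum~\cite{LM2}. In the quotient by $S^1$, all $p$ strata become fixed point sets of a single action, so their contributions add up. This proves Theorem~\ref{thm:main} for free actions. We then remove the fixed circles one at a time by equivariant Dehn surgery. An $N$-surgery upstairs covers a $pN$-surgery downstairs, and the limit $N\to\infty$ gives one factor $p$ for each circle.

For a knot $K$ in an integral homology sphere, let $\Sigma_n(K)$ be the $n$-fold cyclic branched cover. Theorem~\ref{thm:main} has the following consequences.

\begin{Theorem}\label{thm:pgroup}
\begin{enumerate}
\item Let a finite $p$-group $G$ act on a rational homology sphere $\tY$, and put $Y=\tY/G$. Then $\dim\HFr(Y)\leq\dim\HFr(\tY)$. In particular, $Y$ is an L-space over $\F$ if $\tY$ is. If $Y$ is an integral homology sphere, then also $\dim\HFh(Y)\leq\dim\HFh(\tY)$.
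\item Let $q$ be a power of $p$, and suppose $\Sigma_{qn}(K)$ is a rational homology sphere. \textup{(}This always holds for $n=1$.\textup{)} Then
\begin{align*}
\dim\HFr(\Sigma_{qn}(K))&\geq q\dim\HFr(\Sigma_n(K)),\\
\dim\HFh(\Sigma_{qn}(K))&\geq\dim\HFh(\Sigma_n(K)).
\end{align*}
\end{enumerate}
\end{Theorem}

The method also applies to knot Floer homology. Let $\tK\subset\Sigma_q(K)$ be the preimage of $K$. If $t$ generates the covering group, then $t-1$ is invertible on $H_1(\Sigma_q(K);\Z)$. Hence $\Sigma_q(K)$ has exactly one invariant $\Spinc$-structure, which we denote by $\s_0$.

\begin{Theorem}\label{thm:knot}
Let $K$ be a knot in an integral homology sphere $Y$, and let $q$ be a power of $p$. Then, in every Alexander grading $i$,
$$
\dim\HFK(Y,K,i)\leq\dim\HFK(\Sigma_q(K),\tK,\s_0,i).
$$
\end{Theorem}

The proof needs a second limit. We take the connected sum of $K$ with a twist knot, and recover $\dim\HFK(Y,K,i)$ from the Floer homology of a large surgery as the number of twists tends to infinity.

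Section~\ref{sec:swf} recalls the Seiberg--Witten Floer homotopy type and its behavior under coverings. Section~\ref{sec:surgery} collects what we need on large surgeries. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:pgroup} and~\ref{thm:knot} in Section~\ref{sec:app}.

\section{Seiberg--Witten Floer homotopy types}\label{sec:swf}

This section reviews the constructions of \cite{Man,LM1,LM2}. Homology of spaces has coefficients in $\F$ unless others are shown. We write
$$
h(Y,\s)=\dim\HFh(Y,\s),\qquad r(Y,\s)=\dim\HFr(Y,\s).
$$

\subsection{The Conley index}

Let $Y$ be a rational homology sphere with a metric, and $\s$ a $\Spinc$-structure with spinor bundle $S$. Fix a flat connection on the determinant line bundle. The Seiberg--Witten flow is an $S^1$-equivariant flow on the Coulomb slice
$$
V=i\ker d^*\oplus\Gamma(S).
$$
Its linear part is $l=(*d,D)$, where $D$ is the Dirac operator. Let $V^\nu$ be the sum of the eigenspaces of $l$ with eigenvalues in $(-\nu,\nu]$, and project the flow to $V^\nu$. For every sufficiently large Sobolev ball, and for all $\nu$ large relative to its radius, the ball is an isolating neighborhood in $V^\nu$~\cite{Man}.

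We denote the resulting Conley index by $I(Y,\s)$. It is a pointed finite $S^1$-complex, well defined up to equivariant homotopy equivalence and suspension. The next theorem combines \cite{LM1} with the isomorphism between monopole and Heegaard Floer homology \cite{KLT,CGH,Tau}. It is used with the same coefficients in \cite{LM2}.

\begin{Theorem}\label{thm:equiv}
For $I=I(Y,\s)$, we have $\dim\widetilde H_*(I)=h(Y,\s)$. As an $\F[U]$-module, the Borel homology $\widetilde H^{S^1}_*(I)$ is the direct sum of $\F[U,U^{-1}]/U\F[U]$ and a module of dimension $r(Y,\s)$ on which $U$ is nilpotent.
\end{Theorem}

Let $W$ be a Hermitian vector space on which $S^1$ acts by multiplication, and let $S(W)$ be its unit sphere. Put
$$
Z(I,W)=(I\wedge S(W)_+)/S^1.
$$

\begin{Lemma}\label{lem:gysin}
Let $I=I(Y,\s)$. Then $\dim\widetilde H_*(Z(I,\C))=h(Y,\s)$. For all large $n$,
$$
\dim\widetilde H_*(Z(I,\C^n))=n+2r(Y,\s).
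$$
\end{Lemma}
\begin{proof}
The first claim holds because $Z(I,\C)\cong I$.

The circle acts freely on $I\wedge S(\C^n)_+$ away from the base point, so its reduced Borel homology is $\widetilde H_*(Z(I,\C^n))$. The cofibration $S(\C^n)_+\to S^0\to S^{\C^n}$ and the Thom isomorphism give an exact sequence
$$
\cdots\to\widetilde H_*(Z(I,\C^n))\to\widetilde H^{S^1}_*(I)\xrightarrow{U^n}\widetilde H^{S^1}_{*-2n}(I)\to\cdots.
$$
For large $n$, the kernel of $U^n$ has dimension $n+r(Y,\s)$, and the cokernel has dimension $r(Y,\s)$.
\end{proof}

\subsection{Coverings}\label{subsec:cover}

Let $\pi\colon\tY\to Y$ be an unbranched regular covering of rational homology spheres with group $\Z_p=\langle g\rangle$. Put $\omega=e^{2\pi i/p}$. For $j\in\Z/p$, let $L_j$ be the flat line bundle on $Y$ whose sections are the functions on $\tY$ in the $\omega^j$-eigenspace of $g$.

For both manifolds, $H^2(\,\cdot\,;\Z)=\Hom(\pi_1,S^1)$. Hence the kernel of $\pi^*$ on $H^2(Y;\Z)$ consists of the $p$ distinct classes $c_1(L_j)$. It follows that the fiber of $\pi^*\colon\Spinc(Y)\to\Spinc(\tY)$ through $\s$ consists of the $p$ structures
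$$
\s_j=\s\otimes L_j.
$$
Let $G_j\subset\Z_p\times S^1$ be the subgroup generated by $(g,\omega^{-j})$. For $p=2$, these are the groups $\Z_2$ and $\widetilde\Z_2$ of \cite{Nak}.

\begin{Proposition}[{\it Cf.} \cite{LM2}]\label{prop:conley}
The index $I(\tY,\pi^*\s)$ is represented by a pointed finite $\Z_p\times S^1$-complex $\widetilde I$ such that, for every $j$, the $S^1$-space $\widetilde I^{G_j}$ represents $I(Y,\s_j)$.
\end{Proposition}
\begin{proof}
Pull back the metric and the connection. Then $\Z_p\times S^1$ acts on the Coulomb slice $\widetilde V$ of $(\tY,\pi^*\s)$ and preserves the flow. A point of $\widetilde V^{G_j}$ consists of an invariant $1$-form and a spinor $\phi$ with $g\phi=\omega^j\phi$. So $\widetilde V^{G_j}$ is the Coulomb slice of $(Y,\s_j)$.

The flow is defined by local operators and the Hodge projection, and these commute with pull-back. Hence this identification respects the flows, the eigenspaces of $l$, and the projected flows. The Sobolev norms differ by a constant factor.

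Choose the ball, and then $\nu$, large enough for $(\tY,\pi^*\s)$ and for all $(Y,\s_j)$. Let $\widetilde I$ be the $\Z_p\times S^1$-equivariant Conley index, which has the equivariant homotopy type of a finite complex~\cite{Geba}. The $G_j$-fixed part of an invariant index pair is an index pair for the flow on the $G_j$-fixed subspace. This proves the claim.
\end{proof}

\section{Large surgeries}\label{sec:surgery}

Let $K$ be a knot in a rational homology sphere $Y$, with meridian $\mu$ and a longitude $\lambda$. Let $Y_N$ be the result of surgery with slope $\lambda+N\mu$. The order of the first homology of a filling is proportional to the distance of its slope from the rational longitude. Hence $Y_N$ is a rational homology sphere for large $N$, and
\begin{equation}\label{eq:order}
|H_1(Y_N;\Z)|=N\,|H_1(Y;\Z)|+O(1).
\end{equation}

\subsection{Asymptotics}

We recall the large surgery theorem for knots which need not be null-homologous. Each relative $\Spinc$-structure $\xi$ of $(Y,K)$ has an Alexander grading $A(\xi)\in\Q$. The group $\Z$ acts on these structures by adding $\PD[\mu]$, which raises $A$ by $1$. The two orientations of $K$ give two maps $\xi\mapsto\xi_\pm\in\Spinc(Y)$. Each of them identifies the set of $\Z$-orbits with $\Spinc(Y)$.

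The knot Floer complex assigns to $\xi$ a complex $A^+_\xi$ over $\F[U]$, which does not depend on $N$. Since the knot Floer complex is finitely generated,
\begin{equation}\label{eq:far}
H_*(A^+_\xi)\cong HF^+(Y,\xi_\pm)\quad\text{when $\pm A(\xi)$ is large.}
\end{equation}

\begin{Theorem}[\cite{OSrat}, Theorem 4.1; see also \cite{HL}]\label{thm:large}
For large $N$, there are a half-open interval $P_N$ and a bijection
$$
\Xi\colon\Spinc(Y_N)\to\{\xi\mid A(\xi)\in P_N\}
$$
such that $HF^+(Y_N,\mathfrak t)\cong H_*(A^+_{\Xi(\mathfrak t)})$ as $\F[U]$-modules. The endpoints of $P_N$ tend to $-\infty$ and $+\infty$ as $N\to\infty$.
\end{Theorem}

\begin{Proposition}\label{prop:asym}
Let $\Theta$ be $\dim\HFr$ or one of the $n_k$. Then
$$
\Theta(Y_N)=N\,\Theta(Y)+O(1)\qquad(N\to\infty).
$$
\end{Proposition}
\begin{proof}
Both $r(Y,\s)$ and $h(Y,\s)=\dim\ker U+\dim\operatorname{coker}U$ are determined by the module $HF^+(Y,\s)$. So $\Theta$ is a sum, over $\Spinc$-structures, of a function of this module.

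Only finitely many $\xi$ are not covered by \eqref{eq:far}, and their contribution to $\Theta(Y_N)$ is bounded. Let $-\alpha$ and $\beta$ be the endpoints of $P_N$, and fix $\s\in\Spinc(Y)$. Among the remaining $\xi$ with $A(\xi)\in P_N$, there are $\beta+O(1)$ with $A(\xi)>0$ and $\xi_+=\s$. There are $\alpha+O(1)$ with $A(\xi)<0$ and $\xi_-=\s$. Therefore
$$
\Theta(Y_N)=(\alpha+\beta)\Theta(Y)+O(1).
$$
Counting $\Spinc$-structures in the same way and using \eqref{eq:order}, we get $\alpha+\beta=N+O(1)$.
\end{proof}

\subsection{Null-homologous knots}\label{subsec:null}

This subsection is needed only for Theorem~\ref{thm:knot}. Suppose $K$ is null-homologous and $\lambda$ is the Seifert longitude. Put $R=\F[u,v]$.

For $\s\in\Spinc(Y)$, we regard the knot Floer complex as a finitely generated free complex $C=C(K,\s)$ over $R$. It has gradings $A$ and $\delta$, and the Maslov grading is $A+\delta$. The differential $\partial$ preserves $A$, while $A(u)=-1$ and $A(v)=1$. Each of $\partial$, $u$, $v$ lowers $\delta$ by $1$.

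We take $C$ to be reduced, that is, $\partial C\subset(u,v)C$. Then $\overline C=C/(u,v)C$ is $\HFK(Y,K,\s)$. A subscript denotes the part in a given Alexander grading. Put
$$
a_i(C)=\dim H_*\bigl((C/uvC)_i\bigr).
$$
Each basis element of $C$ contributes one dimension to $(C/uvC)_i$, so $a_i(C)\leq\rank C$.

We use the following standard facts \cite{OSknot,Ras}. For the Euler characteristic in (K3), see also \cite{FJR}.
\begin{enumerate}
\item[(K1)] Setting $(u,v)=(1,0)$ or $(0,1)$ gives a complex with homology $\HFh(Y,\s)$.
\item[(K2)] The complex of a connected sum is the tensor product over $R$.
\item[(K3)] There is an isomorphism $\HFK(Y,K,\s,i)\cong\HFK(Y,K,\bar\s,-i)$ which preserves the mod $2$ Maslov grading. The graded Euler characteristic of $\HFK(Y,K)$ is the Alexander polynomial, normalized so that its value at $1$ is $\pm|H_1(Y;\Z)|$.
\item[(K4)] There is an identification $\Spinc(Y_N)=\Spinc(Y)\times\Z/N$. The first coordinate is the unique structure on $Y$ with the same restriction to the knot exterior. Conjugation sends $(\s,i)$ to $(\bar\s,-i)$, and adding $\PD[\mu]$ changes $i$ by $\pm1$. For fixed $i\in\Z$ and large $N$,
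$$
h(Y_N,(\s,i))=a_i(C(K,\s)).
$$
\end{enumerate}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

The proof is by induction on the number $c$ of fixed circles. We first treat $c=0$, and then show how to lower $c$ by surgery.

\subsection{Free actions}

We use the notation of \S\ref{subsec:cover}. Let $\C_j$ be the representation of $\Z_p\times S^1$ on which $g$ acts by $\omega^j$ and $S^1$ acts by multiplication. For integers $m_j\geq0$, put $W=\bigoplus_jm_j\C_j$. Then $\Z_p$ acts on $Z(\widetilde I,W)$.

\begin{Lemma}\label{lem:fixed}
$Z(\widetilde I,W)^{\Z_p}=\bigvee_jZ(\widetilde I^{G_j},\C^{m_j})$.
\end{Lemma}
\begin{proof}
A point $[x,w]$ other than the base point is fixed if and only if some $(g,z)\in\Z_p\times S^1$ fixes both $x$ and $w$. In that case $w$ is an eigenvector of $g$. So $w\in S(m_j\C_j)$ for a unique $j$, and $z=\omega^{-j}$. The condition on $x$ is then $x\in\widetilde I^{G_j}$.
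\end{proof}

\begin{Proposition}\label{prop:free}
For every $\s\in\Spinc(Y)$,
$$
\sum_{j\in\Z/p}r(Y,\s_j)\leq r(\tY,\pi^*\s)
\quad\text{and}\quad
h(Y,\s)\leq h(\tY,\pi^*\s).
$$
\end{Proposition}

The second inequality is due to Lidman and Manolescu~\cite{LM2}, as is the first with a single term on the left.

\begin{proof}
The space $Z(\widetilde I,W)$ has the homotopy type of a finite $\Z_p$-complex. The Smith inequality (\cite{Bredon}, Chapter III) bounds the total dimension of the mod $p$ homology of its fixed point set by that of the space. By Lemma~\ref{lem:fixed} and Proposition~\ref{prop:conley},
$$
\sum_j\dim\widetilde H_*\bigl(Z(I(Y,\s_j),\C^{m_j})\bigr)
\leq\dim\widetilde H_*\bigl(Z(I(\tY,\pi^*\s),\C^{m})\bigr),
$$
where $m=\sum_jm_j$.

Take all $m_j$ equal to a large integer $n$. Lemma~\ref{lem:gysin} gives
$$
pn+2\sum_jr(Y,\s_j)\leq pn+2r(\tY,\pi^*\s),
$$
which is the first inequality. For the second, take $m_0=1$ and $m_j=0$ for $j\neq0$.
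\end{proof}

Summing the first inequality over the fibers of $\pi^*$ gives $\dim\HFr(Y)\leq\dim\HFr(\tY)$. Each non-empty fiber has $p$ elements, so the second inequality gives $n_k(Y)\leq p\,n_k(\tY)$. This is Theorem~\ref{thm:main} for $c=0$.

\subsection{Removing a fixed circle}\label{subsec:remove}

Suppose $c\geq1$. Let $\tK$ be a fixed circle, and $K$ its image in $Y$. The circle $\tK$ has an invariant neighborhood $S^1\times D^2$ on which a generator acts by $(z,w)\mapsto(z,\omega w)$.

Let $\tilde\mu$ be the meridian of $\tK$, and put $\tilde\lambda=S^1\times\{1\}$. The image $\lambda$ of $\tilde\lambda$ is a longitude of $K$. On the first homology of the boundary tori, the projection is given by
\begin{equation}\label{eq:slopes}
\tilde\lambda\mapsto\lambda,\qquad\tilde\mu\mapsto p\mu.
\end{equation}
We define $\tY_N$ and $Y_N$ using these longitudes.

\begin{Lemma}\label{lem:surgery}
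The action on the exterior of $\tK$ extends to $\tY_N$, freely on the new solid torus. The quotient is $Y_{pN}$.
\end{Lemma}
\begin{proof}
The action of the boundary torus on itself by translations extends to the new solid torus. The extension is free off the core, and the stabilizer of a point of the core is the circle subgroup of slope $\tilde\lambda+N\tilde\mu$. The group $\Z_p$ lies in the circle subgroup of slope $\tilde\mu$. These two subgroups meet trivially, since the slopes have intersection number $\pm1$.

Hence $\Z_p$ acts freely on the new solid torus and moves each standard meridian disk off itself. The quotient is a solid torus, whose meridian is the image of $\tilde\lambda+N\tilde\mu$. By \eqref{eq:slopes}, this is $\lambda+pN\mu$.
\end{proof}

\subsection{The inductive step}

Let $(\Theta,\epsilon)$ be $(\dim\HFr,0)$ or $(n_k,1)$. We must show that $\Theta(\tY)\geq p^{c-\epsilon}\Theta(Y)$. Note that $Y$ is a rational homology sphere, by transfer.

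Assume that $c\geq1$ and that the theorem holds for actions with $c-1$ fixed circles. For large $N$, Lemma~\ref{lem:surgery} gives such an action on the rational homology sphere $\tY_N$. Therefore
$$
\Theta(\tY_N)\geq p^{c-1-\epsilon}\,\Theta(Y_{pN}).
$$
Applying Proposition~\ref{prop:asym} to both sides, we obtain
$$
N\,\Theta(\tY)\geq p^{c-1-\epsilon}\cdot pN\,\Theta(Y)+O(1).
$$
Divide by $N$ and let $N\to\infty$. This proves Theorem~\ref{thm:main}.

\subsection{Remarks}

\begin{Remark}
The coefficient field is tied to the order of the group through the Smith inequality. For a solvable group, the theorem can be applied along a composition series if the intermediate quotients have torsion-free integral Floer homology. Without such an assumption, our argument does not reach groups whose order has two prime factors. Nor does it prove the conjecture of \cite{KL} for general maps of non-zero degree.
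\end{Remark}

\begin{Remark}
The hypothesis $b_1(\tY)=0$ is needed in Theorem~\ref{thm:equiv} and Proposition~\ref{prop:asym}. The results of \cite{Large,HLL} for $p=2$ do not require it, and they come with spectral sequences, which our limiting argument does not provide.
\end{Remark}

\section{Applications}\label{sec:app}

We first deduce Theorem~\ref{thm:pgroup}. The remaining subsections prove Theorem~\ref{thm:knot}.

\subsection{Actions of $p$-groups}

\begin{proof}[Proof of Theorem~\ref{thm:pgroup}]
(1) A composition series of $G$ factors $\tY\to Y$ into regular $p$-fold coverings of rational homology spheres, each branched along a possibly empty link. Theorem~\ref{thm:main} applies to each of them. Part (1) of that theorem gives the inequality for $\HFr$. Part (2) shows that $n_k(Y)>0$ implies $n_k(\tY)>0$. If $Y$ is an integral homology sphere, we may take $k=\dim\HFh(Y)$.

(2) The map $\Sigma_{qn}(K)\to\Sigma_n(K)$ is a composition of $\log_pq$ quotient maps of $\Z_p$-actions, each with exactly one fixed circle.
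\end{proof}

\subsection{Complexes of genus one}

The next lemma says that tensoring with a large complex of genus one isolates a single Alexander grading. The splitting in its proof is a form of Petkova's decomposition of thin complexes into squares~\cite{Pet}.

\begin{Lemma}\label{lem:box}
Let $C$ and $D$ be reduced complexes as in \S\ref{subsec:null}. Assume that:
\begin{enumerate}
\item $\overline D_j=0$ for $|j|\geq2$, and $\dim\overline D_1=\dim\overline D_{-1}=b$;
\item $\overline D_1\oplus\overline D_{-1}$ lies in a single mod $2$ Maslov grading;
\item setting $(u,v)=(1,0)$ or $(0,1)$ in $D$ gives one-dimensional homology.
\end{enumerate}
Then
$$
a_i(C\otimes_RD)\leq2b\dim\overline C_i+9\rank C.
$$
If moreover $\overline D$ lies in a single $\delta$-grading, then
$$
a_i(C\otimes_RD)\geq2(b-2)\dim\overline C_i.
$$
\end{Lemma}
\begin{proof}
Choose a homogeneous basis, so that $D=R\otimes\overline D$, and write
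$$
\partial=u\partial_1+v\partial_2+(\text{terms of degree at least $2$ in $u,v$}).
$$
The map $\partial_1$ raises $A$ by $1$, and $\partial_2$ lowers it by $1$. The quadratic part of $\partial^2=0$ shows that $\overline D$ is a module over the exterior algebra $\Lambda$ on $\partial_1,\partial_2$. Let $D^{\mathrm{lin}}$ be $R\otimes\overline D$ with differential $u\partial_1+v\partial_2$.

The maps $\partial_1,\partial_2$ preserve the $\delta$-grading of $\overline D$, and the coefficients of the other terms raise it. So this grading gives a finite filtration of $C\otimes D$, whose associated graded complex is $C\otimes D^{\mathrm{lin}}$. Hence
\begin{equation}\label{eq:lin}
a_i(C\otimes D)\leq a_i(C\otimes D^{\mathrm{lin}}).
\end{equation}
If $\overline D$ lies in one $\delta$-grading, then $D=D^{\mathrm{lin}}$ and equality holds.

The coefficients of $u^2$ and $v^2$ in $\partial$ are maps between $\overline D_1$ and $\overline D_{-1}$, and they vanish by (2). The coefficients of higher powers of $u$ or of $v$ vanish by (1). So (3) says that $(\overline D,\partial_1)$ and $(\overline D,\partial_2)$ have one-dimensional homology. It follows that $\dim\overline D\leq4b+1$. It also follows that the cokernel of $\partial_1\colon\overline D_0\to\overline D_1$ and the kernel of $\partial_2\colon\overline D_1\to\overline D_0$ have dimension at most $1$. Thus the rank $m$ of $\partial_2\partial_1$ on $\overline D_0$ satisfies
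$$
b-2\leq m\leq b.
$$

Choose $m$ homogeneous elements of $\overline D_0$ whose images under $\partial_2\partial_1$ are independent. They generate a free $\Lambda$-submodule. It is a graded direct summand, because $\Lambda$ is self-injective. Hence $D^{\mathrm{lin}}$ is the direct sum of a complex $D'$ of rank at most $4b+1-4m\leq9$ and $m$ copies of the Koszul complex $\Pi$ of $(u,v)$, up to shifts in $\delta$. The homology of $\Pi$ is $\F$, in Alexander grading $0$.

Since $C$ is free, the Koszul sequence $0\to C\to C^2\to C\to\overline C\to0$ is exact. Therefore $(C\otimes\Pi)_i$ is a complex of free $\F[uv]$-modules with homology $\overline C_i$, on which $uv$ acts as zero. This gives $a_i(C\otimes\Pi)=2\dim\overline C_i$. So
$$
a_i(C\otimes D^{\mathrm{lin}})=2m\dim\overline C_i+a_i(C\otimes D'),
$$
and the last term lies between $0$ and $9\rank C$. Together with \eqref{eq:lin}, this proves both claims.
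\end{proof}

\subsection{Branched covers of twist knots}

For $B\geq1$, let $F\subset S^3$ be the plumbing of an unknotted annulus with $B$ full twists and a Hopf band, with Seifert matrix
$$
\mathsf V=\begin{pmatrix}B&1\\0&-1\end{pmatrix}.
$$
Its boundary $J=J_B$ is a twist knot, with
$$
\Delta_J(t)=1+B(2-t-t^{-1}).
$$
For example, $J_1$ is the figure-eight knot.

Since $J$ is alternating, its knot Floer homology is determined by $\Delta_J$ and lies in one $\delta$-grading~\cite{OSalt}. Thus $C(J)$ satisfies all the assumptions of Lemma~\ref{lem:box}, with $b=B$. The lift $\tJ\subset\Sigma_q(J)$ has much larger knot Floer homology. We show that its part in one $\Spinc$-structure obeys the same bound.

\begin{Proposition}\label{prop:twist}
The complex $C(\tJ,\s_0)$ satisfies \textup{(1)--(3)} of Lemma~\ref{lem:box}, with $b\leq B$.
\end{Proposition}
\begin{proof}
The manifold $\Sigma_q(J)$ is the double branched cover of a non-split alternating link \cite{MV,Peters}. So it is an L-space over $\Z$~\cite{OSdouble}, and (3) follows from (K1). The knot $\tJ$ bounds a lift of $F$, so its knot Floer homology vanishes in Alexander gradings $|j|\geq2$. The structure $\s_0$ is self-conjugate by its uniqueness, so (1) follows from (K3). It remains to prove (2) and $b\leq B$.

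\smallskip\noindent
{\it Step 1.}
We use Juh\'asz's decomposition theorem (\cite{J1}, Theorem 1.3, and \cite{J2}, Proposition 5.4). For a nice surface decomposition $M\rightsquigarrow M'$, it identifies $SFH(M')$ with the part of $SFH(M)$ in the outer $\Spinc$-structures. The induced map on $\Spinc$-structures is affine over $H_1(M';\Z)\to H_1(M;\Z)$. For a knot exterior decomposed along disjoint, coherently oriented Seifert surfaces of genus one, the outer structures are those of Alexander grading $1$.

Let $M$ be the sutured complement of $F$, and let $x,y$ be the basis of $H_1(M;\Z)$ dual to the cores of the two bands. Decomposing along the product disk of the Hopf band gives the complement of the twisted annulus. This is a solid torus with core $x$ and two sutures, each running $B$ times around it. By the computation for solid tori (\cite{J2}, Section 9), $SFH(M)\cong\F^B$, with one generator in each of the structures $\xi+kx$, $0\leq k<B$, for some $\xi$.

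Decomposing the exterior of $\tJ$ along all $q$ lifts of $F$ gives $q$ copies of $M$. Hence $\HFK(\Sigma_q(J),\tJ,1)$ has a basis indexed by the vectors
$$
\mathbf k=(k_0,\dots,k_{q-1}),\qquad 0\leq k_l<B.
$$
Two basis elements $\mathbf k,\mathbf k'$ belong to the same $\Spinc$-structure on $\Sigma_q(J)$ only if
\begin{equation}\label{eq:same}
\sum_l(k_l-k'_l)\,t^lx=0\quad\text{in }H_1(\Sigma_q(J);\Z).
\end{equation}

\smallskip\noindent
{\it Step 2.}
Up to units, $\Delta_{\tJ}(t^q)=\prod_{\zeta^q=1}\Delta_J(\zeta t)$. The leading coefficient is $\pm B^q$, and $\HFK(\Sigma_q(J),\tJ,1)$ has dimension $B^q$ by Step 1. So this group lies in a single mod $2$ grading. With the symmetry in (K3), this proves (2).

\smallskip\noindent
{\it Step 3.}
The Alexander module of $J$ has generators $x,y$ and presentation matrix $t\mathsf V-\mathsf V^T$. The off-diagonal entries are units, so we can eliminate $y$. This gives
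$$
H_1(\Sigma_q(J);\Z)=\bigl(\Z[t^{\pm1}]/(t^q-1,\Delta_J)\bigr)\,x.
$$
Thus \eqref{eq:same} means that there are integers $e_l$, $l\in\Z/q$, with
$$
k_l-k'_l=e_l+B(2e_l-e_{l-1}-e_{l+1}).
$$

Suppose $(e_l)$ is not constant. At a maximum of $(e_l)$ with a smaller neighbor, the right side is at least $\max e_l+B$. At a minimum with a larger neighbor, it is at most $\min e_l-B$. These values differ by more than $2B$, which is impossible because $|k_l-k'_l|<B$.

So $(e_l)$ is constant, and hence so is $(k_l-k'_l)$. Within one $\Spinc$-structure, a basis element is therefore determined by $k_0$. This shows $b\leq B$.
\end{proof}

\subsection{Knot Floer homology of cyclic branched covers}

\begin{Lemma}\label{lem:ai}
Let $K$ be a knot in an integral homology sphere $Y$, and let $q$ be a power of $p$. For every $i\in\Z$ and a suitable sign,
$$
a_i(C(K))\leq a_{\pm i}(C(\tK,\s_0)).
$$
\end{Lemma}
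\begin{proof}
Put $\tY=\Sigma_q(K)$, which is a rational homology sphere. Use Seifert longitudes, and take $N$ large and odd. The proof of Lemma~\ref{lem:surgery} works for a cyclic group of any order. It gives an unbranched $\Z_q$-covering $\pi\colon\tY_N\to Y_{qN}$.

Label the $\Spinc$-structures as in (K4), writing $[i]$ for those of $Y_{qN}$. The structure $\pi^*[0]$ is invariant under the covering group, so its first coordinate is $\s_0$. It is self-conjugate and $N$ is odd, so its second coordinate is $0$. The preimage of $\mu$ is the single curve $\tilde\mu$, so $\pi^*\PD[\mu]=\PD[\tilde\mu]$. Hence $\pi^*[i]=(\s_0,\pm i)$.

Factor $\pi$ into $p$-fold coverings, and apply the second inequality of Proposition~\ref{prop:free} to each. We obtain
$$
h(Y_{qN},[i])\leq h(\tY_N,(\s_0,\pm i)).
$$
Now use (K4).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:knot}]
Apply Lemma~\ref{lem:ai} to $K\#J_B$. The branched cover is $\Sigma_q(K)\#\Sigma_q(J_B)$, the lifted knot is $\tK\#\tJ_B$, and the invariant structure is $\s_0\#\s_0$. By (K2),
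$$
a_i\bigl(C(K)\otimes C(J_B)\bigr)\leq a_{\pm i}\bigl(C(\tK,\s_0)\otimes C(\tJ_B,\s_0)\bigr).
$$
Lemma~\ref{lem:box} bounds the left side from below. By Proposition~\ref{prop:twist}, it also bounds the right side from above. The sign is irrelevant by (K3), and we get
\begin{multline*}
2(B-2)\dim\HFK(Y,K,i)\\
\leq2B\dim\HFK(\Sigma_q(K),\tK,\s_0,i)+9\dim\HFK(\Sigma_q(K),\tK,\s_0).
\end{multline*}
The last term does not depend on $B$. Dividing by $2B$ and letting $B\to\infty$ proves the theorem.
\end{proof}

\end{document}
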